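\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\ba}{\mathbf a}
\newcommand{\bd}{\mathbf d}
\newcommand{\tO}{\tilde O}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem{rem}{Remark}
\title{Ginzburg-Landau equations for type I superconductors and the motion of normal/superconducting interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the time dependent Ginzburg-Landau equations in three dimensions, with any Ginzburg-Landau parameter $\kappa<1/\sqrt2$ and a small penetration depth $\e$. The classical macroscopic model of such a superconductor is a vector valued Stefan problem, in which the magnetic field diffuses in the normal phase and has critical strength on the interface. We prove that every smooth solution of this problem in the stable regime is the limit, as $\e\searrow0$, of solutions of the Ginzburg-Landau equations. No symmetry is assumed. The proof rests on approximate solutions of arbitrary order and on a spectrum estimate for a curved moving wall.
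\end{abstract}

\section{Introduction.}
This paper is concerned with the behaviour, for small $\e$, of solutions $(\psi,A,\Phi)$ of the Ginzburg-Landau equations of superconductivity \cite{GE},
\[
(P^\e)\left\{\begin{array}{ll}
\gamma(\psi_t+i\e^{-2}\Phi\psi)=D_A^2\psi+\e^{-2}\kappa^2(1-|\psi|^2)\psi&\text{in }\Omega\times(0,T],\\[2pt]
A_t+\nabla\Phi+\curl\curl A=\im(\bar\psi D_A\psi)&\text{in }\Omega\times(0,T],\\[2pt]
\psi=0,\quad \curl A\times\nu=H\times\nu&\text{on }\partial\Omega\times(0,T],\\[2pt]
(\psi,A)=(\psi^\e_0,A^\e_0)&\text{on }\Omega\times\{0\},
\end{array}\right.
\]
where $D_A=\nabla-i\e^{-2}A$. Here $\Omega$ is a smooth bounded domain of $\R^3$ or of $\R^2\times S^1$ whose second real cohomology vanishes, for instance a ball, a solid torus or a periodic wire. Its outer normal is $\nu$, the applied field $H(x,t)$ is smooth, and $\gamma>0$ is a constant. The material is of type I, that is,
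\begin{equation}\label{typeI}
0<\kappa<1/\sqrt2,\qquad\text{so that}\qquad \kappa^2<H_c:=\kappa/\sqrt2<1/2 .
\end{equation}
The problem is invariant under the gauge transformations $(\psi,A,\Phi)\mapsto(e^{i\chi/\e^2}\psi,A+\nabla\chi,\Phi-\chi_t)$. Up to these and to the work of the applied field, it is a gradient flow of
\[
\mathcal E(\psi,A)=\int_\Omega\Big(\frac{\e^2}2|D_A\psi|^2+\frac{\kappa^2}4(1-|\psi|^2)^2+\frac12|\curl A|^2\Big)dx .
\]

Formal asymptotics predict that $\Omega$ splits into a superconducting region $S_t$, where $|\psi|\to1$ and $\curl A\to0$, and a normal region $N_t=\Omega\setminus\overline{S_t}$, where $\psi\to0$ and $\curl A\to B$, with
\begin{equation}\label{limit}
\left\{\begin{array}{ll}
B_t+\curl\curl B=0,\quad \dv B=0&\text{in }N_t,\\[2pt]
B\cdot n=0,\quad |B|=H_c,\quad \curl B\times n=-VB&\text{on }\Gamma_t=\partial S_t,\\[2pt]
B\times\nu=H\times\nu&\text{on }\partial\Omega .
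\end{array}\right.
\end{equation}
The unit normal $n$ points into $N_t$, and $V$ is the velocity of $\Gamma_t$ in the direction $n$. Let $e=B/H_c$ on $\Gamma_t$, and let $K_e=e\cdot\nabla_en$ be the normal curvature along the field. We call a solution \emph{stable} if
\begin{equation}\label{stable}
\lambda:=\frac{\partial_n|B|}{H_c}=-(V+K_e)>0\ \text{ on }\Gamma_t,\qquad |B|>\kappa^2\ \text{ in }\overline{N_t}.
\end{equation}
The two expressions for $\lambda$ agree because $\frac12\nabla|B|^2=(B\cdot\nabla)B+B\times\curl B$. The second condition says that the field exceeds the nucleation threshold, and it holds whenever $|B|\ge H_c$.

In a wire with axial field $B=(0,0,b)$, problem \eqref{limit} is the one-phase Stefan problem: $b_t=\Delta b$ in $N_t$, and $b=H_c$, $\partial_nb=-H_cV$ on $\Gamma_t$. Classical solutions were constructed by Hanzawa \cite{Ha}. If $b>H_c$, then \eqref{stable} holds for $t>0$ by Hopf's lemma, while $\lambda<0$ corresponds to the ill posed supercooled problem. Solutions without any symmetry are given in Remark \ref{examples}.

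The Stefan model of the transition goes back to the 1950s; see Keller \cite{Ke}. Its vector form and its formal derivation from the Ginzburg-Landau equations are found in Chapman, Howison and Ockendon \cite{CHO} and Chapman \cite{Ch}; see also Dorsey \cite{Do}. On the rigorous side, the planar wall was constructed in \cite{CHMO}, and Bronsard and Stoth \cite{BS} obtained the Stefan problem as a limit of radially symmetric solutions in a wire. Later work on type I materials, such as \cite{COS,CGOS}, concerns energy minimizers. To our knowledge the dynamical limit has remained open without radial symmetry, even in a wire. We prove the following.

\begin{thm}\label{main}
Assume \eqref{typeI}. Let $(B,\Gamma_t)_{0\le t\le T}$ be a solution of \eqref{limit}, smooth up to the boundary, which satisfies \eqref{stable} and $S_t\subset\subset\Omega$. Then for all small $\e$ there are smooth initial data $(\psi^\e_0,A^\e_0)$ for which $(P^\e)$ has a solution on $[0,T]$ with
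\begin{equation}\label{rate}
\sup_{0\le t\le T}\Big(\big\||\psi|-\mathbf 1_{S_t}\big\|_{L^2(\Omega)}+\big\|\curl A-B\,\mathbf 1_{N_t}\big\|_{L^2(\Omega)}\Big)\le C\e^{1/2}.
\end{equation}
The same is true for all initial data within $H^1$ distance $\e^{17}$ of these which have the same values of $\psi$ and $A\cdot\nu$ on $\partial\Omega$.
\end{thm}

No smallness of $T$ is required. We make no claim in the unstable regime or past singularities of \eqref{limit}.

There is no comparison principle for $(P^\e)$. We use the scheme by which Chen, Hilhorst and Logak \cite{CHL} removed the assumption of radial symmetry for the mass conserved Allen-Cahn equation. It originates with de Mottoni and Schatzman \cite{MS} and Alikakos, Bates and Chen \cite{ABC}; recent work in this line on two-phase flows includes \cite{AFLM,AM}. It has three steps.
\begin{enumerate}
\item Build a solution $(\psi_k,A_k,\Phi_k)$ up to errors $O(\e^{k+1})$. Its transition layer is centered on a graph over $\Gamma_t$, whose height is found order by order.
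\item Bound the spectrum of the operator linearized at $(\psi_k,A_k)$ from below, uniformly in $\e$.
\item Estimate the error, spending a small fraction of the dissipation on the nonlinear terms.
\end{enumerate}
In \cite{CHL} the second step could be taken from \cite{MS,Chen}. Here it is the main difficulty. The Maxwell field has no spectral gap in the normal phase, and the translation mode of the wall is coupled to the phase of $\psi$ by terms of size $\e^{-1}$. We write the leading part of the quadratic form as a sum of squares, with a weight which is positive because $\kappa<1/\sqrt2$. Two Rellich identities then eliminate the phase. What remains at order $\e^{-1}$ is exactly the coefficient $\lambda$ of \eqref{stable}. The gauge fixing that we use is the customary one in the stability theory of vortices, where decompositions into squares also play a role \cite{GS}.

Section 2 contains the error estimate. In Section 3 we prove the spectrum estimate and solve the linearized equations across the wall. Section 4 collects formulas in local coordinates, and Section 5 constructs the approximate solution. A linear boundary value problem is treated in the appendix.

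\section{Error Estimate}
We write $\|\cdot\|$ for the $L^2$ norm, and $c,C$ for positive constants independent of $\e$ and $t$. Let $\mathcal V$ be the space of $R=(\varphi,a)\in H^1(\Omega;\mathbb C\times\R^3)$ with $\varphi=0$ and $a\cdot\nu=0$ on $\partial\Omega$. Given a pair $(\psi,A)$, set
\[
g=\gamma\im(\bar\psi\varphi)-\e\dv a,\qquad
\cQ(R)=\frac{d^2}{d\theta^2}\Big|_{\theta=0}\mathcal E(\psi+\theta\varphi,A+\theta\e a)+\int_\Omega g^2 .
\]
Explicitly,
\begin{align*}
\cQ(R)=\int_\Omega\Big\{&|\e D_A\varphi-ia\psi|^2+2\e\, a\cdot\im(\varphi\,\overline{D_A\psi})-\kappa^2(1-|\psi|^2)|\varphi|^2\\
&+2\kappa^2(\re\bar\psi\varphi)^2+\e^2|\curl a|^2+g^2\Big\}.
\end{align*}
The estimate required in step 2 is
\begin{equation}\label{spec}
\e^{-2}\cQ(R)\ge c\,\e^4\|\nabla R\|^2-C\|R\|^2\qquad\forall R\in\mathcal V .
\end{equation}

\begin{lem}\label{error}
Let $k\ge16$. Assume that $(\psi_k,A_k,\Phi_k)$ is smooth, satisfies the boundary conditions of $(P^\e)$, satisfies the two equations up to errors which are uniformly $O(\e^{k+1})$, and that
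\begin{equation}\label{bounds}
|\psi_k|+\e^2|\nabla\psi_k|+|A_k|+|\nabla A_k|+|\Phi_k|\le C .
\end{equation}
Assume also \eqref{spec} at $(\psi_k,A_k)(t)$ for all $t\in[0,T]$. If $\e$ is small and $R(0)\in\mathcal V$ satisfies $\|R(0)\|_{H^1}\le\e^k$, then the equations and boundary conditions of $(P^\e)$ have a solution $(\psi_k+\varphi,\,A_k+\e a,\,\Phi_k+g)$ on $[0,T]$ with this initial value of $R=(\varphi,a)$, and
\[
\sup_{0\le t\le T}\|R(t)\|_{H^1}\le C\e^{k-6}.
\]
\end{lem}

\begin{proof}
With this choice of $\Phi$, the equations become
\begin{equation}\label{Req}
(\gamma\varphi_t,a_t)-\Delta R=\mathcal B R+\mathcal N(R)+O(\e^k),
\end{equation}
with $\varphi=0$, $a\cdot\nu=0$ and $\curl a\times\nu=0$ on $\partial\Omega$. Here $\mathcal B$ is linear, $\mathcal N$ is polynomial, and
\[
|\mathcal BR|\le C\e^{-4}(|R|+|\nabla R|),\qquad |\mathcal N(R)|\le C\e^{-4}(|R||\nabla R|+|R|^2+|R|^3).
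\]
For these boundary conditions, $\|a\|_{H^1}\le C(\|\curl a\|+\|\dv a\|+\|a\|)$ and $\|R\|_{H^2}\le C(\|\Delta R\|+\|R\|)$. The semilinear parabolic system \eqref{Req} has a unique local solution in $C_tH^1\cap L^2_tH^2$, which continues as long as its $H^1$ norm is bounded.

Let $[0,T^\e]$ be the largest subinterval of $[0,T]$ on which $\|R\|_{H^1}\le\e^9$. Test \eqref{Req} with $R$. The term $i\Phi_k\varphi$ drops out, and the linear terms give $\e^{-2}\cQ(R)$. By Sobolev's inequality,
\[
\frac12\frac d{dt}(\gamma\|\varphi\|^2+\|a\|^2)+\e^{-2}\cQ(R)\le C\e^5\|R\|_{H^1}^2+C\e^k\|R\| .
\]
By \eqref{spec} and Gronwall's inequality, $\sup\|R\|^2+\e^4\int_0^{T^\e}\|\nabla R\|^2dt\le C\e^{2k}$. Next test with $-\Delta R$. Since $\|\mathcal N(R)\|\le C\e^5\|R\|_{H^2}$, we get
\[
\frac d{dt}\big(\gamma\|\nabla\varphi\|^2+\|\curl a\|^2+\|\dv a\|^2\big)\le C\e^{-8}\|R\|_{H^1}^2+C\e^{2k}.
\]
Integration gives $\|R\|_{H^1}\le C\e^{k-6}<\frac12\e^9$ on $[0,T^\e]$. Hence $T^\e=T$.
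\end{proof}

\begin{rem}
Any smooth solution with the same initial data is gauge equivalent to this one. Indeed, reaching the above gauge amounts to solving a Neumann problem for a heat equation in $\chi$ with a globally Lipschitz nonlinearity.
\end{rem}

\section{The linearized operator}
\subsection{The planar wall}
Let $W(f,q)=\frac12f^2q^2+\frac{\kappa^2}4(1-f^2)^2$. By \cite{CHMO}, the system $U_0''=\nabla W(U_0)$ for $U_0=(f,q)$, namely
\begin{equation}\label{wall}
f''=q^2f-\kappa^2(1-f^2)f,\qquad q''=f^2q\qquad(\rho\in\R),
\end{equation}
has a solution with $(f,q)(-\infty)=(1,0)$, $f(+\infty)=0$, $q'(+\infty)=H_c$, and $f'<0<q'$. We normalize it by $f(0)=\frac12$ and put
\[
\sigma=f(1-f),\qquad\langle\rho\rangle=1+\max(\rho,0).
\]
The weight $\sigma$ increases on $\rho<0$ and decreases on $\rho>0$. The letter $\Pi$ stands for any function $C\langle\rho\rangle^m$ with $C,m$ independent of $\e$.

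\begin{lem}\label{weight}
Under \eqref{typeI},
\begin{equation}\label{key}
f'^2-f^2q^2\ge c\,\sigma^2\quad\text{on }\R .
\end{equation}
Moreover $fq\le|f'|\le C\langle\rho\rangle\sigma$ and $|f''|+fq'\le\Pi\sigma$. The function $f$ has Gaussian decay at $+\infty$, and $(q+q')/(1-f)$ decays exponentially at $-\infty$.
\end{lem}

\begin{proof}
The first integral of \eqref{wall} reads
\[
f'^2-f^2q^2=H_c^2(1-f^2)^2-q'^2=m\,\big(H_c(1-f^2)+q'\big),\qquad m:=H_c(1-f^2)-q' .
\]
With $z=-f'/f$ we have $m'=f^2(2H_cz-q)$ and $m(+\infty)=0$. Wherever $m\le0$ we have $z\le q$, and so $m'<0$ because $2H_c<1$. From such a point on, $m$ would be negative and decreasing, which is impossible. Thus $m>0$ and $z>q$. As $q\sim H_c\rho$ at $+\infty$, this gives the Gaussian decay.

Next, $m=\int_\rho^\infty f^2(q-2H_cz)\le\int_\rho^\infty f^2z=f^2/2$, so that $z^2-q^2\le H_c$. Hence $q-2H_cz\ge cz$ for large $\rho$, and then $m\ge cf^2/2$. This proves the claims on $\rho\ge0$.

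The rest point $(1,0)$ is hyperbolic, and $q,q'\sim Ce^\rho$ at $-\infty$. The function $y=1-f$ satisfies $y''\le2\kappa^2y$ and $y'>0$. Therefore $y'\le\sqrt2\kappa y$, and $y\ge ce^{\sqrt2\kappa\rho}$ for $\rho\le0$. Since $\sqrt2\kappa<1$, the ratio $(q+q')/y$ decays exponentially. The remaining claims follow from the first integral and \eqref{wall}.
\end{proof}

Let $\cT$ be the class of smooth functions of $\rho$ which, with all their derivatives, decay exponentially at $-\infty$ and grow at most polynomially at $+\infty$. Let $\cP\subset\cT$ consist of those $y$ for which, for some polynomial $y^\flat$, the difference $y-y^\flat$ and its derivatives decay exponentially at $+\infty$. Then $q\in\cP$, $f'/f\in\cT$ and $f\cT\subset\cP$. The linearization of \eqref{wall} is $\cL=-\partial_\rho^2+W''(U_0)$, that is,
\[
\cL(u,y)=\big(-u''+(q^2+\kappa^2(3f^2-1))u+2fqy,\ -y''+f^2y+2fqu\big),
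\]
and $\cL U_0'=0$.

\subsection{A Spectrum Estimate}
Put $L=|\log\e|^2$. We write $\tO(\e^j)$ for $O(\e^jL^m)$ with some fixed $m$, and $O(\e^\infty)$ for a quantity which is $O(\e^j)$ for all $j$.

Let $\Sigma$ bound a region compactly contained in $\Omega$. Let $r$ be the signed distance to $\Sigma$, negative inside, and let $\rho=r/\e$, $n=\nabla r$. The projection on $\Sigma$ is denoted by $s$. Let $e$ be a unit tangent field, $\tau=e\times n$, and $V$ a function on $\Sigma$, all extended constantly along the normals. The frame $(n,\tau,e)$ is positively oriented. On $\Sigma$ set $K=\dv n$ and $K_e=e\cdot\nabla_en$. These data may depend on $\e$ and $t$, provided they are uniformly smooth in a tubular neighborhood of fixed width inside $\Omega$.

We consider pairs $(\psi,A)$ which obey the bounds \eqref{bounds} and have the following form.

\medskip\noindent
(H1) On $\{\rho\ge L\}$, $\psi$ and $\nabla\psi$ are $O(\e^\infty)$, and $b\cdot\curl A\ge\kappa^2+c$ for some unit vector field $b$ with $|\nabla b|\le C$.

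\medskip\noindent
(H2) On $\{\rho\le3L\}$, $(\psi,A)$ is gauge equivalent to $(F,\e Q)$ with $F>0$. On $\{\rho\le-L\}$, $F-1$ and $Q$ are $O(\e^\infty)$ in $C^2$. In the \emph{layer} $\{|\rho|\le3L\}$,
\begin{gather*}
F=f+\e f_1+O(\e^2\Pi f),\quad \e\nabla F=f'n+O(\e\Pi f),\quad Q=q\tau+\e Q_1+O(\e^2\Pi),\\
-\e^2\Delta F+|Q|^2F-\kappa^2(1-F^2)F=\e\gamma Vf'+O(\e^2\Pi f),\\
\dv(F^2Q)=-\gamma f^2p_0+O(\e\Pi f^2).
\end{gather*}
Here $Q_1\in\cT^3$, $U_1:=(f_1,Q_1\cdot\tau)\in f\cT\times\cP$ and $p_0\in\cP$, uniformly smoothly in $s$, and
\begin{equation}\label{first}
\cL U_1=\big((K+\gamma V)f',\,(K+V)q'\big),\qquad p_0''=\gamma f^2p_0 .
\end{equation}

\begin{pro}\label{spectrum}
Assume \eqref{typeI}, {\rm(H1)}, {\rm(H2)} and $V+K_e\le-c$. Then \eqref{spec} holds for all small $\e$.
\end{pro}

\begin{proof}
Call a term \emph{negligible} if it is $O(\e^\infty)\|R\|_{H^1}^2$. We shall prove that, up to negligible terms,
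\begin{equation}\label{goal}
\cQ(R)\ge-C\e^2\|R\|^2 .
\end{equation}
By \eqref{bounds} we also have $\e^{-2}\cQ(R)\ge c\|\nabla R\|^2-C\e^{-4}\|R\|^2$. Combining the two lower bounds for $\e^{-2}\cQ$ with weights $1-\e^4$ and $\e^4$ gives \eqref{spec}.

We may take $R$ smooth. For the rest of the proof we use the variable $x/\e$. Thus $\e\nabla$ becomes $\nabla$, $\e D_A$ becomes an operator $D$, and the gradients of $n,\tau,e,V,b$ are $O(\e)$. On $\{\rho\le3L\}$ we use the gauge of (H2) and write $\varphi=u+iv$.

\medskip\noindent
\emph{Step 1. Localization.} Up to negligible terms, $\varphi$ enters $\cQ$ on $\{\rho\ge L\}$ only through $|D\varphi|^2-\kappa^2|\varphi|^2$, and $u$ enters on $\{\rho\le-L\}$ only through $|\nabla u|^2+2\kappa^2u^2$. If $B_A$ is the magnetic field of $A$, then
\[
\curl\im(\bar zDz)=\im(\overline{Dz}\times Dz)-B_A|z|^2,\qquad |\im(\overline{Dz}\times Dz)|\le|Dz|^2 .
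\]
Integrating against $b$, we find $\int|Dz|^2-\kappa^2|z|^2\ge c\int|z|^2$ for $z\in H^1_0(\{\rho>L\})$.

Take a smooth nondecreasing $\theta$ with $\theta(x)=\exp x$ for $x\le0$ and $\theta=\pi/2$ for $x\ge1$. Let $\Theta$ be $\theta(\delta(|\rho|-2L))$, cut off on $L\le|\rho|\le L+1$ so as to vanish for $|\rho|\le L$. Then $|\nabla\Theta|^2\le C\delta^2\sin^2\Theta+O(\e^\infty)$. Apply
\[
|Dz|^2=|D(z\cos\Theta)|^2+|D(z\sin\Theta)|^2-|\nabla\Theta|^2|z|^2
\]
to $\varphi$ on $\{\rho\ge L\}$, and the same formula with $\nabla$ to $u$ on $\{\rho\le-L\}$. For a small fixed $\delta$, the pieces containing $\sin\Theta$ absorb the last term. We may therefore assume that $u$ is supported in $\{|\rho|<3L\}$ and $v$ in $\{\rho<3L\}$. The field $a$ is not cut off.

\medskip\noindent
\emph{Step 2. New unknowns and error terms.} Define $\alpha,\chi,\bar a,w,\beta$ and $h=h(s)$ by
\begin{gather*}
u=f'\alpha,\qquad v=F\chi,\qquad \bar a=a-\nabla\chi=q'\alpha\,\tau+w,\\
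\curl a=q''\alpha\,e+\beta,\qquad h=\int_0^1\alpha\,d\rho .
\end{gather*}
Set $\cM=\|R\|^2$, $\|h\|^2=\int_{\Sigma/\e}h^2$ and
\[
\cG=\int\sigma^2|\nabla\alpha|^2+\int_{\rho\le3L}\langle\rho\rangle^{-2}F^2|w|^2+\int(|\beta|^2+g^2).
\]
We write $X\simeq Y$ if, for every $\delta>0$ and all small $\e$,
\[
|X-Y|\le\delta(\cG+\e\|h\|^2)+C_\delta\e^2\cM+\text{negligible terms}.
\]
Expressions containing the profiles or $h$ are integrated over the layer, where the volume element is $(1+\tO(\e))\,d\rho\,ds$.

Let $\ell(s)^2$ and $M(s)^2$ be the integrals over $|\rho|\le3L$, along the normal through $s$, of the densities of $\cG$ and $\cM$. From the monotonicity of $\sigma$ on each half line,
\begin{equation}\label{poinc}
\sigma|\alpha-h|\le C(1+|\rho|)^{1/2}\ell,\qquad\text{and also}\quad\|\nabla h\|^2\le C\cG .
\end{equation}
Next, $\chi_\rho=(a-w)\cdot n$. Integrate this from $\rho_0$ to $\rho$, average over $\rho_0\in[-1,0]$, and use that $f$ decreases. This gives
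\begin{equation}\label{vbound}
|v|\le C\langle\rho\rangle f\,M+\tO(1)\,\ell\qquad(0\le\rho\le3L).
\end{equation}

Let $\mathfrak g$ denote any of $\sigma|\nabla\alpha|$, $F|w|/\langle\rho\rangle$, $|\beta|$, $|g|$. Let $\mathfrak h$ denote $\sigma|\alpha|$ or $|h|$ in the layer. Let $G(\rho)\ge0$ be any function with $G\le\Pi$ which decays exponentially at $-\infty$. By \eqref{poinc} and \eqref{vbound},
\begin{gather*}
\|\mathfrak h\|^2\le\tO(1)(\cG+\|h\|^2),\qquad \|\Pi v\|^2\le C\cM+\tO(1)\cG,\\
\int_{-3L}^{3L} G\,(|v|+f|a|)\,d\rho\le CM+\tO(1)\ell .
\end{gather*}
No logarithm multiplies $\cM$ or $M$. Hence, by the Cauchy-Schwarz inequality, each of the following has integral $\simeq0$:
\begin{gather}
\tO(\e)\,\mathfrak g\,(\mathfrak g+\mathfrak h),\qquad \tO(\e^2)\,\mathfrak h\,(\mathfrak h+|v|+|a|),\label{E1}\\
\e\,\mathfrak g\,(\Pi|v|+|a|),\qquad \e^2(\Pi v^2+|a|^2),\label{E2}\\
\e\,G\,\sigma|\alpha-h|\,(|v|+f|a|).\label{E3}
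\end{gather}

Up to $O(\theta^3)$, the function $F+\theta\varphi$ has modulus $F+\theta u+\frac12\theta^2F\chi^2$ and phase $\theta\chi-\theta^2u\chi/F$. Writing the energy in modulus and phase, and discarding $|\psi|^2|a|^2$ on $\{\rho>3L\}$, we obtain $\cQ\ge\cQ_1+\cQ_2+\int g^2$, where
\begin{align*}
\cQ_1&=\int_{\rho\le3L}\Big\{|\nabla u|^2+(|Q|^2+\kappa^2(3F^2-1))u^2+4Fu\,Q\cdot\bar a+F^2|\bar a|^2\Big\}+\int|\curl a|^2,\\
\cQ_2&=\int\Big\{\big(-\Delta F+|Q|^2F-\kappa^2(1-F^2)F\big)F\chi^2-\frac{2u\chi}F\dv(F^2Q)\Big\}.
\end{align*}
By (H2) and \eqref{E1}--\eqref{E3},
\begin{equation}\label{Q2}
\cQ_2\simeq\e\int\gamma Vff'\chi^2+\e\int2\gamma ff'p_0\,h\chi .
\end{equation}

\medskip\noindent
\emph{Step 3. A sum of squares.} Replacing $(F,Q)$ by $(f,q\tau)$ in the layer lowers $\cQ_1$ by $\e\int W'''(U_0)[U_1,U_0',U_0']\,\alpha^2$, up to terms \eqref{E1}. Since $\cL U_0'=0$, the terms without derivatives then equal
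\[
(f'f'''+q'q''')\alpha^2+2q'''\alpha\,w\cdot\tau+f^2|w|^2 .
\]
Further, $|\nabla u|^2=f'^2|\nabla\alpha|^2+2f'f''\alpha\alpha_\rho+f''^2\alpha^2$. As $\curl a=\curl\bar a$,
\begin{gather*}
\int|\curl a|^2=\int\Big\{|\beta|^2+2\bar a\cdot\curl(q''\alpha e)-q''^2\alpha^2\Big\},\\
\curl(q''\alpha e)=f^2q\,\nabla\alpha\times e-q'''\alpha\,\tau+q''\alpha\curl e .
\end{gather*}
Here $\tau\cdot(\nabla\alpha\times e)=-\alpha_\rho$, and $\tau\cdot\curl e=-\e K_e+\tO(\e^2)$ by \eqref{frame} below. On adding, the terms in $\alpha\,w\cdot\tau$ cancel. Up to terms \eqref{E1}, the integrand in the layer becomes
\begin{multline*}
f'^2|\nabla\alpha|^2-f^2q^2|\nabla\alpha\times e|^2+f^2|w+q\nabla\alpha\times e|^2+|\beta|^2\\
+\partial_\rho\big[(f'f''-q'q'')\alpha^2\big]-2\e K_e\,q'q''\alpha^2 .
\end{multline*}
By \eqref{key} and $fq\le C\langle\rho\rangle\sigma$, the first line is at least $c(\sigma^2|\nabla\alpha|^2+\langle\rho\rangle^{-2}f^2|w|^2+|\beta|^2)$. Outside the layer, $\bar a=w$ and $\curl a=\beta$. We integrate the $\rho$ derivative by parts, using $\dv n=\e K+\tO(\e^2)$. Up to terms $\simeq0$, this gives
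\begin{equation}\label{Q1}
\cQ_1+\int g^2\ge c\,\cG+\e\int\Big\{W'''(U_0)[U_1,U_0',U_0']-Kf'f''+(K-2K_e)q'q''\Big\}\alpha^2 .
\end{equation}

\medskip\noindent
\emph{Step 4. Elimination of the phase.} Let $Y$ be a bounded vector field with compact support and $\nabla Y=O(\e)$. The Rellich identity $a\cdot(Y\times\curl a)=Y\cdot\big((a\cdot\nabla)a-\frac12\nabla|a|^2\big)$ and the relation $g=\gamma Fv-\dv a$ give
\[
\e\int\big\{\gamma Fv\,Y\cdot a+a\cdot(Y\times\curl a)\big\}=\e\int(Y\cdot a)\,g+O(\e^2\cM)\simeq0 .
\]
Insert $a=\nabla\chi+q'\alpha\tau+w$ in the first term and $\curl a=q''\alpha e+\beta$ in the second. The terms with $w$ and $\beta$ are of type \eqref{E2}. Also $\int F^2\chi\,Y\cdot\nabla\chi=-\frac12\int\chi^2\dv(F^2Y)$, and $\dv(F^2Y)=2ff'\,Y\cdot n+O(\e\Pi F^2)$. Therefore
\begin{equation}\label{rellich}
\e\int\Big\{-\gamma ff'\chi^2\,Y\cdot n+\gamma fq'\alpha v\,Y\cdot\tau+q''\alpha\,a\cdot(Y\times e)\Big\}\simeq0 .
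\end{equation}
We use this for two fields $Y$, both cut off at distance $c/\e$ from the surface.

First take $Y=Vn$. The last term in braces is $-Vq''\alpha\,(q'\alpha+w\cdot\tau+\tau\cdot\nabla\chi)$. The part with $w$ is of type \eqref{E1}. After an integration by parts along $\tau$, the part with $\nabla\chi$ contributes at most $\int\Pi|v|\,(\e\sigma|\nabla\alpha|+\e^2\sigma|\alpha|)\simeq0$. Thus
\begin{equation}\label{normal}
\e\int\gamma Vff'\chi^2\simeq-\e\int Vq'q''\alpha^2 .
\end{equation}

Next we show that the last term of \eqref{Q2} is $\simeq0$. For a smooth function $\Xi(\rho,s)$ put
\[
I(\Xi)=\e\int h\,(\Xi'\,a\cdot n+\gamma f\,\Xi\,v).
\]
Take $Y=\mu(s)\tau$ in \eqref{rellich}, with $\mu$ smooth on $\Sigma$, and replace $\alpha$ by $h$. This is allowed by \eqref{E3} with $G=C(q+q')/(1-f)$. We get $I(\mu q')\simeq0$.

We also have $I(\Xi)\simeq0$ if $\Xi$ and its derivatives decay exponentially at both ends. Indeed, cutting $\Xi$ off at the edge of the layer costs a negligible term, and then
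\[
0\simeq\e\int g\,h\,\Xi=\e\int\big\{\gamma Fv\,h\,\Xi+a\cdot\nabla(h\Xi)\big\}\simeq I(\Xi),
\]
by \eqref{E1} and because $\e\int|\Xi||\nabla h||a|\le C\e\,\cG^{1/2}\cM^{1/2}$.

Now take $\Xi=-p_0'$. By \eqref{first} it has a finite limit at $+\infty$, so it is the sum of some $\mu q'$ and an exponentially decaying function. Hence $I(\Xi)\simeq0$. Again by \eqref{first}, $\Xi'=-\gamma f^2p_0$ and $-\Xi''+\gamma f^2\Xi=2\gamma ff'p_0$. Integrating by parts in $\rho$, and using $\chi_\rho=(a-w)\cdot n$ and \eqref{E1}, we find
\begin{equation}\label{tangential}
\e\int2\gamma ff'p_0\,h\chi\simeq\e\int h\,(\Xi'\chi_\rho+\gamma f^2\Xi\chi)\simeq I(\Xi)\simeq0 .
\end{equation}

\medskip\noindent
\emph{Step 5. The first order coefficient.} By \eqref{Q2}, \eqref{Q1}, \eqref{normal} and \eqref{tangential}, we have $\cQ\ge c\,\cG+\e\int Z\alpha^2$ up to terms $\simeq0$, where
\[
Z=W'''(U_0)[U_1,U_0',U_0']-Kf'f''+(K-2K_e-V)q'q'' .
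\]
Since $|Z|\le\Pi\sigma^2$, \eqref{poinc} shows that $\e\int Z\alpha^2\simeq\e\int_{\Sigma/\e}h^2\int_\R Z\,d\rho\,ds$.

Differentiate the first equation of \eqref{first} and integrate it against $U_0'$. The right side gives $\frac12(K+V)H_c^2$. The second component of $U_1''$ tends to $-(K+V)H_c$ at $+\infty$, so
\[
\int_\R U_0'\cdot\cL U_1'=\big[U_0''\cdot U_1'-U_0'\cdot U_1''\big]_{-\infty}^{+\infty}=(K+V)H_c^2 .
\]
Hence $\int_\R W'''(U_0)[U_1,U_0',U_0']=-\frac12(K+V)H_c^2$. As $\int f'f''=0$ and $\int q'q''=\frac12H_c^2$,
\[
\int_\R Z\,d\rho=-(V+K_e)H_c^2\ge c .
\]
Thus $\cQ\ge c(\cG+\e\|h\|^2)$ up to terms $\simeq0$. Choosing $\delta$ small proves \eqref{goal}.
\end{proof}

\subsection{Solvability across the wall}
\begin{lem}\label{ode}
{\rm(i)} For $(S_1,S_2)\in f\cT\times\cP$, the system $\cL(u,y)=(S_1,S_2)$ has a unique solution in $f\cT\times\cP$ with $u(0)=0$.

{\rm(ii)} For $c_0>0$ and $S\in\cP$, the equation $-y''+c_0f^2y=S$ has a unique solution in $\cP$ with a prescribed value of $(y^\flat)'(0)$.

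{\rm(iii)} For $S_3\in\cP$ and $S_4\in f^2\cT$, there is a unique $(p,\vartheta)\in\cP\times\cT$ with
\[
p'-f^2\vartheta'=S_3,\qquad \gamma f^2p-(f^2\vartheta')'=S_4 .
\]
\end{lem}

\begin{proof}
(i) The limit system at $-\infty$ is hyperbolic, so the solutions which decay there form an affine space of dimension two. On $[\rho_0,\infty)$ put $u=fU$, choose $y_S\in\cP$ with $-y_S''=S_2$, and solve
\begin{align*}
U(\rho)&=c_1+\int_{\rho_0}^\rho f(x)^{-2}\int_x^\infty f^2\big(S_1/f-2\kappa^2f^2U-2qy\big)\,dx'\,dx,\\
y(\rho)&=y_S+c_2+c_3\rho+\int_\rho^\infty(x-\rho)f^2(y+2qU)\,dx .
\end{align*}
The map from $y$ to $U$ loses at most two powers of $\rho$. The three other linear maps carry a Gaussian factor. For large $\rho_0$ this is therefore a contraction in suitable polynomially weighted sup norms. We obtain an affine space of dimension three of solutions with the required behaviour at $+\infty$.

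The two affine spaces lie in a space of dimension four. They meet if their directions intersect in a line only. So it suffices to show that any solution $(u,y)\in f\cT\times\cP$ of $\cL(u,y)=0$ is a multiple of $U_0'$; this also gives uniqueness. Its Wronskian with $U_0'$ is constant and vanishes at $-\infty$, whence $y'(+\infty)=0$. Writing $u=f'\alpha_1$, $y=q'\alpha_2$ and integrating by parts, we get
\[
\int_\R\Big\{f'^2\alpha_1'^2+q'^2\alpha_2'^2+2fq|f'|q'(\alpha_1-\alpha_2)^2\Big\}=\Big[uu'-\frac{f''}{f'}u^2+yy'-\frac{q''}{q'}y^2\Big]_{-\infty}^{+\infty}=0 .
\]
Thus $\alpha_1=\alpha_2$ is constant.

(ii) The solutions which decay at $-\infty$ form an affine line, and they belong to $\cP$ because $f^2$ has Gaussian decay. The direction of this line is spanned by a positive, increasing, convex function, whose slope at $+\infty$ is positive.

(iii) Necessarily $-p''+\gamma f^2p=S_4-S_3'$. Then $(p^\flat)'-S_3^\flat$ is a constant, which must vanish, and (ii) determines $p$. Consequently $\vartheta'=f^{-2}(p'-S_3)=f^{-2}\int_\rho^\infty(S_4-\gamma f^2p)$ lies in $\cT$. We integrate it from $-\infty$.
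\end{proof}

\section{Differential Geometry: local coordinates}
Let $\Sigma=\bigcup_t\Sigma_t\times\{t\}$ be any smooth family of surfaces as in Section 3.2, with a smooth unit tangent field $e$. Its normal velocity is $V=-\partial_tr$. On functions of $(\rho,s,t)$,
\begin{equation}\label{chain}
\e\nabla=n\,\partial_\rho+\e\nabla^\Sigma,\qquad \e\partial_t=-V\partial_\rho+\e\partial_t^\Sigma,\qquad \e^2\Delta=\partial_\rho^2+\e(\dv n)\partial_\rho+\e^2\Delta^\Sigma .
\end{equation}
The operators marked with $\Sigma$ differentiate in $(s,t)$ only. Their coefficients are smooth in $r=\e\rho$, so they expand in powers of $\e$ with coefficients polynomial in $\rho$.

From $(X\times Y)\cdot\curl z=Y\cdot\nabla_Xz-X\cdot\nabla_Yz$ and $\curl n=0$ we get, on $\Sigma_t$,
\begin{equation}\label{frame}
e\cdot\curl\tau=K-K_e,\qquad \tau\cdot\curl e=-K_e,\qquad n\cdot\curl e=\dv\tau .
\end{equation}
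The operator $n\cdot\curl$ contains no $\rho$ derivative. If $\ba\cdot n=0$, neither does $\dv\ba$, and
\begin{equation}\label{curls}
\e\curl\ba=n\times\partial_\rho\ba+\e(\cdots),\qquad (\e^2\curl\curl\ba)_{\rm tan}=-\partial_\rho^2\ba+\e(\cdots).
\end{equation}
The omitted terms contain no $\rho$ derivative in the first formula, and at most one in the second. In particular, by \eqref{frame},
\begin{equation}\label{curlq}
\tau\cdot\e^2\curl\curl(q\tau)=-q''-\e Kq'+\e^2(\cdots).
\end{equation}

We identify $(A,\Phi)$ with the space-time form $\cA=A\cdot dx-\Phi\,dt$, on which gauge transformations act by $\cA\mapsto\cA+d\chi$. The pull-back of a form to $\Sigma$ is denoted by $\iota_\Sigma^*$. If $B=\curl A$ and $E=-A_t-\nabla\Phi$, then for spatial vectors $X,Y$,
\begin{equation}\label{forms}
d\cA(X,Y)=B\cdot(X\times Y),\qquad d\cA(\partial_t+X,Y)=-(E+X\times B)\cdot Y .
\end{equation}

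\section{The approximate solution}
Fix $k\ge16$ and let $J=k+3$. We first carry out the inner expansion around an arbitrary pair $(\Sigma,e)$. This produces boundary conditions for the outer field, and these in turn determine the surface.

\subsection{Inner expansion}
We look for $\psi=Fe^{i\e\vartheta}$, $A=\e\ba$, $\Phi=\e p$, with $\ba\cdot n=0$ and
\[
(F,\ba,p,\vartheta)\approx\sum_{j\ge0}\e^j(f_j,\ba_j,p_j,\vartheta_j)(\rho,s,t),\qquad f_0=f,\quad\ba_0=q\tau .
\]
With $Q=\ba-\e^2\nabla\vartheta$, the equations are
\begin{align}
\gamma\e^2F_t-\e^2\Delta F+|Q|^2F-\kappa^2(1-F^2)F&=0,\label{i1}\\
\big(\e^2(\ba_t+\nabla p+\curl\curl\ba)+F^2Q\big)_{\rm tan}&=0,\label{i2}\\
p_\rho-F^2\vartheta_\rho+\e\,n\cdot\ba_t+n\cdot\curl(\e\curl\ba)&=0,\label{i3}\\
\gamma F^2(p+\e^2\vartheta_t)-\e^2\dv(F^2\nabla\vartheta)+\dv(F^2\ba)&=0.\label{i4}
\end{align}
By Section 4, each left side is a power series in $\e$ without negative powers.

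\paragraph{The zeroth order.} Equations \eqref{i1} and \eqref{i2} reduce to \eqref{wall}. The other two read
\[
p_0'-f^2\vartheta_0'=-q'\,n\cdot\curl e,\qquad \gamma f^2p_0-(f^2\vartheta_0')'=-f^2q\dv\tau .
\]
Lemma \ref{ode}(iii) solves them, and \eqref{frame} shows that $p_0''=\gamma f^2p_0$.

\paragraph{Higher orders.} We construct $f_j\in f\cT$, $\ba_j\in\cP^2$, $p_j\in\cP$ and $\vartheta_j\in\cT$ by induction on $j\ge1$. At order $\e^j$, equations \eqref{i1} and \eqref{i2} prescribe
\[
\cL(f_j,\ba_j\cdot\tau)\in f\cT\times\cP\qquad\text{and}\qquad(-\partial_\rho^2+f^2)(\ba_j\cdot e)\in\cP
\]
in terms of lower orders. Then \eqref{i3} and \eqref{i4} take the form of Lemma \ref{ode}(iii) for $(p_j,\vartheta_j)$, with data depending also on $f_j$ and $\ba_j$.

The data lie in the stated classes for the following reasons. Every term of \eqref{i1} contains a factor $F$ or a derivative of it. Every term of \eqref{i4} contains two such factors, and so does every term of \eqref{i2}, \eqref{i3} which involves $\vartheta$. All the data decay at $-\infty$ because $(1,0,0,0)$ is an exact solution.

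Thus Lemma \ref{ode} applies. By \eqref{curls}, we can choose the free slope of $(\ba_j\cdot e)^\flat$ so that $\tau\cdot\e\curl\ba^\flat$ vanishes at $\rho=0$ at order $\e^j$. For $j=1$, \eqref{chain} and \eqref{curlq} give the first equation of \eqref{first}. Inductively, each coefficient is a finite sum of fixed functions of $\rho$, multiplied by smooth functions of finitely many derivatives of $\Sigma$ and $e$.

\paragraph{The far field.} Take polynomial parts in \eqref{i2} and \eqref{i3}. We see that $\cA^\flat=\e(\ba^\flat\cdot dx-p^\flat dt)$ is a formal solution of
\begin{equation}\label{maxwell}
A_t+\nabla\Phi+\curl\curl A=0 .
\end{equation}
Its data on $\Sigma$ have the form
\begin{equation}\label{data}
\iota_\Sigma^*\cA^\flat\approx\sum_{j\ge1}\e^j\eta_j[\Sigma,e],\qquad(\curl A^\flat)_{\rm tan}\approx\Big(H_c+\sum_{j\ge1}\e^jb_j[\Sigma,e]\Big)e,
\end{equation}
where $\eta_j$ and $b_j$ are smooth functions of finitely many derivatives of $\Sigma$ and $e$.

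\subsection{Outer expansion and the height function}
Let $\Gamma$, $N$, $S$ be the space-time sets swept out by $\Gamma_t$, $N_t$, $S_t$. Let $\cF$ be the two-form associated by \eqref{forms} with $B$ and $E=\curl B$. By \eqref{limit}, $d\cF=0$ on $\overline N$ and $\iota_\Gamma^*\cF=0$.

The second cohomology of $\Omega$ vanishes. So the exact sequence of the pair $(\Omega\times[0,T],\overline S)$ provides a closed one-form $\omega$ near $\overline S$ and a one-form $\cA_0$ on $\overline N$ with $d\cA_0=\cF$ and $\iota_\Gamma^*(\cA_0-\omega)=0$. After a gauge transformation which vanishes on $\Gamma$, we have $\cA_0=\omega$ at all points of $\Gamma$.

The flux through the holes of $S$ has to be quantized. Let $\omega_i$ be closed forms near $\overline S$ with integer periods which give a basis of its first cohomology. Put $\omega^\e=\omega+\e\sum\xi_i\omega_i$. We treat $\xi$ as a parameter with $|\xi|\le1$. At the end we choose it, for each small $\e$, so that the periods of $\omega^\e$ lie in $2\pi\e^2\mathbb Z$.

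As in \cite{CHL}, the corrected interface is a graph,
\[
\Gamma_t^\e=\Big\{s+\sum_{j=1}^J\e^jh_j(s,t)\,n(s,t):\ s\in\Gamma_t\Big\},\qquad\text{and}\quad\cA^{out}=\sum_{j=0}^J\e^j\cA_j .
\]
For $j\ge1$, $\cA_j$ is to solve \eqref{maxwell} in $\overline N$, and its magnetic field $B_j$ is to satisfy $B_j\times\nu=0$ on $\partial\Omega$. Each $\cA_j$ is extended smoothly across $\Gamma$. Then \eqref{maxwell} holds up to $O(\e^\infty)$ within distance $\tO(\e)$ of $N$.

Let $B^{out}$ be the magnetic field of $\cA^{out}$, and let $e^\e=B^{out}_{\rm tan}/|B^{out}_{\rm tan}|$ on $\Gamma^\e$. In view of \eqref{data} we require, up to $O(\e^{J+1})$,
\begin{equation}\label{effective}
\iota_{\Gamma^\e}^*(\cA^{out}-\omega^\e)=\sum_{j=1}^J\e^j\eta_j[\Gamma^\e,e^\e],\qquad|B^{out}_{\rm tan}|=H_c+\sum_{j=1}^J\e^jb_j[\Gamma^\e,e^\e].
\end{equation}
Pull these relations back to $\Gamma$ and expand in $\e$. They hold at order zero. At order $j\ge1$ they read
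\begin{equation}\label{linbc}
\iota_\Gamma^*\big(\cA_j+h_j\,\cF(n,\cdot)\big)=g_1,\qquad e\cdot B_j+\lambda h_j=g_2\qquad\text{on }\Gamma,
\end{equation}
where $g_1,g_2$ are smooth and are determined by $\xi$ and the orders below $j$. Here we used Cartan's formula together with $\cA_0=\omega$ on $\Gamma$. We also used that the normal component of $B^{out}$ on $\Gamma^\e$ is $O(\e)$ and enters $|B^{out}_{\rm tan}|$ through its square.

Let $X$ be a smooth vector field, compactly supported in $\Omega$, with $X=E\times B/H_c^2$ on $\Gamma$. By \eqref{limit}, $X\cdot n=V$ and $E+X\times B=0$ on $\Gamma$. The next lemma is proved in the appendix.

\begin{lem}\label{linear}
Assume $\lambda>0$. For every smooth vector field $\mathbf f$ on $\overline N$ there is a smooth $a$ on $\overline N$ such that
\[
\left\{\begin{array}{ll}
a_t+\nabla(X\cdot a-\dv a)+\curl\curl a=\mathbf f&\text{in }N_t,\\
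a\cdot e=0,\quad\dv a=0,\quad e\cdot\curl a=\lambda\,a\cdot\tau&\text{on }\Gamma_t,\\
a\cdot\nu=0,\quad\curl a\times\nu=0&\text{on }\partial\Omega .
\end{array}\right.
\]
\end{lem}

To solve \eqref{linbc}, subtract from $\cA_j$ a smooth form, supported near $\Gamma$, which satisfies \eqref{linbc} with $h_j=0$. This removes $g_1,g_2$ and puts a smooth source $\mathbf f$ into \eqref{maxwell}. Take $a$ from Lemma \ref{linear}, take $X\cdot a-\dv a$ as scalar potential, and set $h_j=-a\cdot\tau/H_c$.

By \eqref{forms}, the form $\cF(n,\cdot)$ takes the values $H_c,0,0$ on the tangent vectors $\tau$, $e$, $\partial_t+X$ of $\Gamma$. The new potential takes the values $a\cdot\tau$, $a\cdot e$, $\dv a$ on them. So both conditions hold, and the induction continues. We solve separately for each monomial in $\xi$, so that all coefficients are polynomials in $\xi$. Hence \eqref{effective} holds up to $O(\e^{J+1})$ in every $C^m$ norm, uniformly in $\xi$.

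\subsection{Matching}
From now on $(\Sigma,e)=(\Gamma^\e,e^\e)$, and the inner series are truncated at order $J$. By a uniformly smooth gauge transformation vanishing on $\Gamma^\e$, we make the $n$ component of $\cA^{out}-\omega^\e$ vanish near $\Gamma^\e$. Write
\[
\cA^{out}-\omega^\e-\cA^\flat=\e(\bd\cdot dx-d_0\,dt),\qquad\bd\cdot n=0 .
\]
We claim that, with all derivatives in $(\rho,s,t)$,
\begin{equation}\label{match}
\bd,\ d_0=\tO(\e^J)\qquad\text{for }|\rho|\le4L .
\end{equation}
By \eqref{data}, \eqref{effective} and \eqref{curls}, the values of $\bd$, $\partial_\rho\bd$ and $d_0$ at $\rho=0$ are $O(\e^J)$. The tangential and normal parts of \eqref{maxwell} give
\[
\partial_\rho^2\bd=\e\,\mathcal D_1(\bd,\partial_\rho\bd,d_0)+\tO(\e^{J+1}),\qquad\partial_\rho d_0=\mathcal D_2(\bd,\partial_\rho\bd)+\tO(\e^{J+1}),
\]
where $\mathcal D_1,\mathcal D_2$ are linear differential operators in $(s,t)$ with uniformly smooth coefficients. To begin with, $\bd$, $\partial_\rho\bd$, $d_0$ and all their $(s,t)$ derivatives are $\tO(1)$. Integrating the first equation and then the second improves a bound $\tO(\e^j)$ with $j<J$ to $\tO(\e^{j+1})$. Further $\rho$ derivatives are read off from the equations. This proves \eqref{match}.

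\subsection{Construction of the Approximate Solution}
Let $\zeta$ be a smooth function of $\rho/L$, equal to $1$ for $|\rho|\le3L$ and to $0$ for $|\rho|\ge4L$. Define
\begin{align*}
\psi_k&=\big(\zeta F+(1-\zeta)\mathbf 1_{\{\rho<0\}}\big)\exp\Big(i\e\zeta\vartheta+i\e^{-2}\textstyle\int\omega^\e\Big),\\
A_k\cdot dx-\Phi_k\,dt&=\omega^\e+\e\zeta\,(\ba\cdot dx-p\,dt)+(1-\zeta)\mathbf 1_{\{\rho>0\}}(\cA^{out}-\omega^\e).
\end{align*}
For $\rho\ge4L$ these mean $0$ and $\cA^{out}$. The exponential is single valued by the choice of $\xi$. The boundary conditions and \eqref{bounds} hold.

In the layer, the errors in the equations of $(P^\e)$ are $\tO(\e^{J-1})$ by construction. For $-4L\le\rho\le-L$ the inner solution is $(1,0,0,0)+O(\e^\infty)$. For $L\le\rho\le4L$ the functions $F$, $\ba-\ba^\flat$ and $p-p^\flat$ are $O(\e^\infty)$. By \eqref{match}, the cut-off therefore also produces errors $\tO(\e^{J-1})$. For $|\rho|\ge4L$ the equations hold exactly. So all errors are $O(\e^{k+1})$.

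On $\{\rho\ge L\}$ we have $\curl A_k=B+O(\e)$, and (H1) holds with $b=B/|B|$ by \eqref{stable}. Section 5.1 gives (H2), with $Q_1=\ba_1-\vartheta_0'n$. The value of $V+K_e$ for $(\Gamma^\e,e^\e)$ is $-\lambda+O(\e)$. Thus Proposition \ref{spectrum} and Lemma \ref{error} apply.

Finally, for $|\rho|\le4L$ we have $|\psi_k|=f(\rho)+\tO(\e)$ and $\curl A_k=q'(\rho)e^\e+\tO(\e)$, while $B=H_ce^\e+\tO(\e)$ in the part of this set lying in $N_t$. The surface $\Gamma_t^\e$ is within $O(\e)$ of $\Gamma_t$. Hence \eqref{rate} holds for $(\psi_k,A_k)$. Lemma \ref{error} with $k=16$ transfers it to the exact solutions, and Theorem \ref{main} is proved.\qed

\begin{rem}\label{examples}
Stable solutions of \eqref{limit} without symmetry are plentiful. Take any analytic family of embedded tori in $\R^3$, with an analytic unit tangent field $e$ such that $V+K_e<0$. The conditions $B=H_ce$, $\dv B=0$ and $\curl B\times n=-VB$ determine $B$ and $\partial_nB$ on $\Gamma$. The Cauchy-Kovalevskaya theorem then solves $B_t=\Delta B$ near $\Gamma$. Since $\iota_\Gamma^*\cF=0$, also $\iota_\Gamma^*d\cF=0$, which gives $\partial_n\dv B=n\cdot(B_t+\curl\curl B)=0$ on $\Gamma$. Hence $\dv B\equiv0$. Theorem \ref{main} applies, on a short time interval, in a slightly larger solid torus with $H=B$.
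\end{rem}

\paragraph{Appendix A}: Proof of Lemma \ref{linear}.

\noindent
The problem is not coercive in $H^1$, and we use the elliptic regularization of Kohn and Nirenberg \cite{KN}. Regard $a$ as a one-form. Its Lie derivative along $X$ is $\nabla(X\cdot a)-X\times\curl a$. The flow of $X$ carries $N_0$ onto $N_t$, and after pulling back the equation becomes
\[
a_t+X\times\curl a+\curl\curl a-\nabla\dv a=\mathbf f
\]
on the fixed manifold $\overline{N_0}$, with a metric depending on $t$. Extend the metric, $X$, $e$ and $\lambda\ge c$ to $t\in\R$, constant for large $|t|$. Extend $\mathbf f$ with compact support.

Put $a=\exp(\Lambda t)\,y$, $\mathbf f_\Lambda=\exp(-\Lambda t)\,\mathbf f$ and $\mathcal D=(\curl,\dv)$. We call $y\cdot e=0$ on $\Gamma$ and $y\cdot\nu=0$ on $\partial\Omega$ the essential conditions. For $0<\delta\le1$ we seek $y\in H^1(N_0\times\R)$ satisfying them, such that for all $z$ in the same class
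\[
(y_t+\Lambda y+X\times\curl y,z)+(\mathcal Dy,\mathcal Dz)+\int_\Gamma\lambda\,(y\cdot\tau)(z\cdot\tau)+\delta(y,z)_{H^1}=(\mathbf f_\Lambda,z).
\]
All products are taken in space-time. For $\Lambda$ large, independently of $\delta$, this form is coercive. The Lax-Milgram lemma and elliptic regularity give a solution which lies in every $H^m$.

Let $T_i$ be finitely many vector fields, independent of $t$ and including $\partial_t$, which generate the vector fields tangent to the boundary of $N_0\times\R$. Let them act on $y$ through a metric connection for which $n,\tau,e$ are parallel along $\Gamma$ and $\nu$ is parallel along $\partial\Omega\times\R$. Then the products $T^I$ and their formal adjoints preserve the essential conditions. Set $Y_{-1}=0$ and
\[
X_m=\sum_{|I|\le m}\|T^Iy\|^2,\qquad Y_m=\sum_{|I|\le m}\Big(\|\mathcal DT^Iy\|^2+\|\tau\cdot T^Iy\|_{L^2(\Gamma)}^2+\delta\|T^Iy\|_{H^1}^2\Big).
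\]
The symbol of $\mathcal D$ in the normal direction is injective. Therefore
\begin{equation}\label{nonchar}
\text{each first derivative of $z$ is a smooth linear combination of }\mathcal Dz,\ T_iz,\ z .
\end{equation}
In particular, $\|[\mathcal D,T^I]y\|^2\le C(X_m+Y_{m-1})$ for $|I|\le m$.

Now test with $(T^I)^*z$, where $z=T^Iy$. We have
\[
(\mathcal Dy,\mathcal D(T^I)^*z)=\|\mathcal Dz\|^2+([T^I,\mathcal D]y,\mathcal Dz)+(\mathcal Dy,[\mathcal D,(T^I)^*]z).
\]
The last term is a sum of products of $T^{I'}\mathcal Dy$, $|I'|\le m-1$, with derivatives of $z$ of order at most one. Apply \eqref{nonchar} to these, and move each $T_i$ off $z$ by an integration by parts. Both commutator terms are then bounded by
\[
C(X_m+Y_m)^{1/2}(X_m+Y_{m-1})^{1/2}.
\]
The same bound holds for the term with $X\times\curl y$, and for the commutators arising from the boundary term and from the term in $\delta$. The time derivative contributes $O(X_m)$. Since $\lambda\ge c$, summing over $I$ and using Young's inequality gives
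\[
\Lambda X_m+Y_m\le C_m\big(X_m+Y_{m-1}+\|\mathbf f_\Lambda\|_{H^m}^2\big),
\]
with $C_m$ independent of $\delta$ and $\Lambda$. By induction, $X_m+Y_m$ is bounded uniformly in $\delta$ once $\Lambda\ge\Lambda_m$.

Let $\delta\to0$. By \eqref{nonchar} we obtain a weak solution with $T^Iy\in H^1$ for $|I|<m$. The equation expresses the second normal derivative through derivatives of lower normal order. So $y$ has any prescribed Sobolev regularity if $m$ is large. The remaining boundary conditions of the lemma are the natural conditions of the weak formulation.

It remains to see that $a$ does not depend on $\Lambda$. The difference $\tilde a$ of two such solutions satisfies $\frac d{dt}\|\tilde a(t)\|^2\le C_0\|\tilde a(t)\|^2$. It is $O(\exp(\Lambda t))$ in $L^2$ as $t\to-\infty$, where $\Lambda$ is the smaller of the two parameters. If $2\Lambda>C_0$, it vanishes. Hence $a$ is smooth.\qed

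\begin{thebibliography}{99}
\bibitem{AFLM} H. Abels, M. Fei, Y. Liu, M. Moser, Higher order convergence for the sharp interface limit of 3D Navier--Stokes/Allen--Cahn systems, arXiv:2606.30532.
\bibitem{AM} H. Abels, H. Mumtaz, Sharp interface limit for a mass-conserving Navier-Stokes/Allen-Cahn system with different viscosities, arXiv:2604.11597.
\bibitem{ABC} N. Alikakos, P. Bates, X. Chen, Convergence of the Cahn-Hilliard equation to the Hele-Shaw model, Arch. Rational Mech. Anal. 128 (1994).
\bibitem{BS} L. Bronsard, B. Stoth, The Ginzburg-Landau equations of superconductivity and the one-phase Stefan problem, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 15 (1998).
\bibitem{Ch} S. J. Chapman, Asymptotic analysis of the Ginzburg-Landau model of superconductivity: reduction to a free boundary model, Quart. Appl. Math. 53 (1995).
\bibitem{CHMO} S. J. Chapman, S. D. Howison, J. B. McLeod, J. R. Ockendon, Normal/superconducting transitions in Landau-Ginzburg theory, Proc. Roy. Soc. Edinburgh Sect. A 119 (1991).
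\bibitem{CHO} S. J. Chapman, S. D. Howison, J. R. Ockendon, Macroscopic models for superconductivity, SIAM Review 34 (1992).
\bibitem{Chen} X. Chen, Spectrum for the Allen-Cahn, Cahn-Hilliard, and phase-field equations for generic interfaces, Comm. Partial Differential Equations 19 (1994).
\bibitem{CHL} X. Chen, D. Hilhorst, E. Logak, Mass conserved Allen-Cahn equation and volume preserving mean curvature flow, arXiv preprint (2009); Interfaces Free Bound. 12 (2010).
\bibitem{CGOS} S. Conti, M. Goldman, F. Otto, S. Serfaty, A branched transport limit of the Ginzburg-Landau functional, J. \'Ec. polytech. Math. 5 (2018).
\bibitem{COS} S. Conti, F. Otto, S. Serfaty, Branched microstructures in the Ginzburg-Landau model of type-I superconductors, SIAM J. Math. Anal. 48 (2016).
\bibitem{Do} A. T. Dorsey, Dynamics of interfaces in superconductors, Ann. Physics 233 (1994).
\bibitem{GE} L. P. Gor'kov, G. M. Eliashberg, Generalization of the Ginzburg-Landau equations for non-stationary problems in the case of alloys with paramagnetic impurities, Soviet Phys. JETP 27 (1968).
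\bibitem{GS} S. Gustafson, I. M. Sigal, The stability of magnetic vortices, Comm. Math. Phys. 212 (2000).
\bibitem{Ha} E. Hanzawa, Classical solutions of the Stefan problem, T\^ohoku Math. J. 33 (1981).
\bibitem{Ke} J. B. Keller, Propagation of a magnetic field into a superconductor, Phys. Rev. 111 (1958).
\bibitem{KN} J. J. Kohn, L. Nirenberg, Non-coercive boundary value problems, Comm. Pure Appl. Math. 18 (1965).
\bibitem{MS} P. de Mottoni, M. Schatzman, Geometrical evolution of developed interfaces, Trans. Amer. Math. Soc. 347 (1995).
\end{thebibliography}
\end{document}
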